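\documentclass{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Rect}{\mathcal R}

\begin{document}
\title{Undecidability of phase transitions at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide whether a classical lattice model has a phase transition, even for translation-invariant nearest-neighbor interactions on $\Z^2$ with finitely many spin values and bounded integer energies. From a Turing machine we build an interaction in which thermal fluctuations start computations at random places, and in which the faulty computations cancel exactly. If the machine runs forever, the model has the phase diagram of the Ising model. If it halts, the Gibbs measure is unique and the pressure is analytic at every positive temperature.
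\end{abstract}
\maketitle

\section{Introduction}

\subsection{Phase transitions: physics motivation}

A classical lattice model is described by a finite table, which gives the energy of neighboring spins. The first question about such a model is whether it has a phase transition: a positive temperature at which several Gibbs measures coexist, or at which the pressure is singular. The answer is always negative in dimension $1$. It is positive for the Ising model in dimension $2$, whose pressure was computed by Onsager \cite{Ons44}.

There are general sufficient conditions on both sides. Contour methods prove coexistence for many models at low temperature (see \cite{FV17,Geo11}), and the constructive criterion of Dobrushin and Shlosman \cite{DS85} proves uniqueness by a computation in a finite box. One may ask whether some procedure settles the question for every table.

\subsection{Undecidability: computer science motivation}

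At temperature zero there is no such procedure. Ground states can encode tilings, hence Turing machines \cite{Ber66,GWPN09}, and the same is true of the limits of Gibbs measures as the temperature vanishes \cite{CH10,GST23}. For quantum systems, the spectral gap is undecidable \cite{CPW15} and the ground state phase diagram is uncomputable \cite{BCW21}. These constructions need computations whose errors are absent or become rare. At a fixed positive temperature, every local constraint is violated with positive density, and the pressure can be computed to any precision from finite boxes.

The same obstacle appears for probabilistic cellular automata. Ergodicity is undecidable when transition probabilities may vanish \cite{Too00}, and Marsan and Sablik \cite{MS24} proved that stochastic stability, a property of the zero-noise limit, is undecidable. Two recent results allow a fixed amount of noise. Marcovici and Taati \cite{MT26} show that one cannot decide whether an automaton with positive rates has a stationary Bernoulli measure in dimension at least $2$. Douglas and Mghirbi \cite{DM26} show that one cannot decide whether a noisy quantum circuit stores information. To our knowledge, the decidability of equilibrium phase transitions at positive temperature has remained open.

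\subsection{Undecidability at positive temperature}

We show that the existence of a phase transition is undecidable in every dimension $d\geq2$, for both of the meanings above. We also show that the critical temperature cannot be approximated by an algorithm, even for models known to have a transition.

The starting point is the mechanism of \cite{MS24}. There, the noise itself creates seeds, each seed starts a Turing machine, and a halting run produces the symbol that ends up winning. We let thermal fluctuations create the seeds on top of an Ising model, and we let a halting run favor the spin $+1$. Halting runs are extremely rare, but they act as a magnetic field, and any positive field destroys the transition.

In \cite{MS24}, faulty runs become negligible because the noise tends to $0$. Here the temperature is fixed and faulty runs are far more frequent than correct ones, so three more ingredients are needed.
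\begin{itemize}
\item Runs carry random signs subject to parity rules, and the contribution of an incomplete or faulty run averages to exactly zero. This combines the classical high-temperature expansion with the finite tiling problem. It is inspired by the way Kari \cite{Kar94} used that problem and parity bits to prove that surjectivity of cellular automata is undecidable.
\item Up to $100$ runs may overlap without disturbing each other. Their total effect is then a uniform field $h$, up to an error bounded by a high power of $h$.
\item The Ising model in a field $h$ tolerates such an error at all the temperatures we need, including the critical one.
\end{itemize}

\subsection{Description of the paper}

Section \ref{sec:def} gives the definitions and the known results that we use. Sections \ref{sec:ising} and \ref{sec:tiles} can be read separately. The former proves Theorem \ref{thm:robust}, on perturbations of the Ising model in a small field. The latter builds the tiles that simulate overlapping runs. In section \ref{sec:undec} we define the interaction and prove the main results, Theorem \ref{thm:main} and Corollary \ref{cor:main}.

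\section{Phase transitions for lattice models}\label{sec:def}

We use the supremum distance $d(\cdot,\cdot)$ on $\Z^2$, with closed balls $B(x,n)$ and $B_n=B(0,n)$. We write $x\sim y$ when $y-x\in\{\pm e_1,\pm e_2\}$. Edges, paths and neighbors refer to this relation, and $\partial\Lambda$ is the set of sites outside $\Lambda$ with a neighbor in $\Lambda$. The total variation distance between the marginals of $\mu$ and $\nu$ on $\Delta$ is denoted by $\|\mu-\nu\|_\Delta$.

An \emph{interaction} $\Phi$ consists of a finite set $\Sp$ and maps $\Phi_0:\Sp\to\Z$ and $\Phi_1,\Phi_2:\Sp^2\to\Z$. Its formal energy is
\[
H(\omega)=\sum_{x\in\Z^2}\Big(\Phi_0(\omega_x)+\Phi_1(\omega_x,\omega_{x+e_1})+\Phi_2(\omega_x,\omega_{x+e_2})\Big).
\]
Fix an inverse temperature $\beta\in(0,\infty)$. For a finite $\Lambda$ and a boundary condition $\xi\in\Sp^{\Lambda^c}$, let $\gamma_\Lambda^\xi$ be the probability on $\Sp^\Lambda$ proportional to $e^{-\beta H}$, where only the terms that involve $\Lambda$ are kept. With \emph{free} boundary condition we keep only the terms inside $\Lambda$, and we call the normalizing constant $Z_\Lambda$. A \emph{Gibbs measure} is a probability on $\Sp^{\Z^2}$ whose conditional laws on finite sets are the $\gamma_\Lambda^\xi$. It is enough to check this on single sites \cite[Theorem 1.33]{Geo11}. The \emph{pressure} is $P_\Phi(\beta)=\lim_n|B_n|^{-1}\log Z_{B_n}$.

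\begin{defn}[Phase transition]
An interaction has \emph{coexistence} at $\beta$ if it has several Gibbs measures at $\beta$. Its \emph{critical temperature} is the supremum of $1/\beta$ over these values, or $0$ if there are none. It has a \emph{singularity} at $\beta$ if $P_\Phi$ is not analytic at $\beta$.
\end{defn}

\begin{defn}[Weak mixing]
An interaction is \emph{weakly mixing} at $\beta$ if there are $C,c>0$ such that, for all finite $\Delta\subset\Lambda$ and all $\xi,\xi'$,
\[
\|\gamma_\Lambda^\xi-\gamma_\Lambda^{\xi'}\|_\Delta\leq C\sum_{x\in\Delta}e^{-c\,d(x,\Lambda^c)}.
\]
\end{defn}

Letting $\Lambda$ increase to $\Z^2$ shows that weak mixing excludes coexistence.

The \emph{Ising model} with parameters $(\beta,h)$ has spins $\sigma_x=\pm1$ and weight $\exp(\beta\sum\sigma_x\sigma_y+h\sum\sigma_x)$, where the first sum is over edges. Its measures on $\Lambda$ with constant boundary conditions are denoted by $\mu_\Lambda^\pm$. They are stochastically monotone in the boundary condition. For $h=0$, there is coexistence exactly when $\beta>\beta_c=\frac12\log(1+\sqrt2)$, and the pressure $P_{\rm Ising}$ is singular at $\beta_c$ \cite{Ons44,FV17}. We also use four published theorems.

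\begin{enumerate}
\item[(LY)] \emph{Lee--Yang theorem} \cite{LY52}. On a finite graph, let $\mathrm{cut}(S)$ be the number of edges leaving a set $S$ of vertices. If $\beta\geq0$ and all $|z_x|<1$, then $\sum_Se^{-2\beta\,\mathrm{cut}(S)}\prod_{x\in S}z_x\neq0$.
\item[(PW)] \emph{Censoring} \cite{PW13}. Start a finite ferromagnetic Ising model from the configuration $+1$ and apply a fixed sequence of single-site heat-bath updates. Omitting some updates makes the result stochastically larger. Starting from $-1$, it makes the result smaller.
\item[(BM)] \emph{Disagreement percolation} \cite{BM94}. Consider a nearest-neighbor Markov field on a finite set $U$, possibly inhomogeneous. Suppose that at each site, any two conditional laws given the neighbors are within $p$ in total variation. Then a change of boundary condition changes the marginal on $\Delta$ by at most the probability that an open path joins $\Delta$ to a neighbor of $\partial U$, in site percolation on $U$ with parameter $p$.
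\item[(MOS)] \emph{Weak mixing in the plane} \cite{MOS94}, with the cluster expansion of \cite{OP90}; see also \cite{SS95}. An interaction on $\Z^2$ that is weakly mixing at $\beta$ is completely analytic on squares. In particular it has no singularity at $\beta$.
\end{enumerate}
A heat-bath update of a block is a limit of sequences of single-site updates in this block, so (PW) also holds for blocks. We use (MOS) only for the assertion about analyticity.

\section{Ising model in a small field}\label{sec:ising}

The Ising model with $h>0$ is known to be weakly mixing \cite{SS95,Ott20}. We need this property to survive perturbations whose size is a fixed power of $h$, and which need be neither monotone nor of finite range.

Let $\sigma^{x,\pm}$ be $\sigma$ with the spin at $x$ set to $\pm1$. For a positive probability $\nu$ on $\{\pm1\}^\Lambda$, and $x\in\Lambda$ with all its neighbors in $\Lambda$, define the \emph{excess field} $u_x$ by
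\begin{equation}\label{eq:excess}
\log\frac{\nu(\sigma^{x,+})}{\nu(\sigma^{x,-})}=2\beta\sum_{y\sim x}\sigma_y+2h+u_x(\sigma).
\end{equation}

\begin{thm}\label{thm:robust}
There is an absolute constant $h_0>0$ with the following property. Let $0<h\leq h_0$, $0<\beta\leq1/h$ and $L=4\lceil h^{-5}\rceil+1$. Let $\Lambda$ be finite and $V\cup\partial V\subset\Lambda$. Suppose that the excess fields of two positive probabilities $\nu,\nu'$ on $\{\pm1\}^\Lambda$ satisfy, for all $x\in V$ and all $\sigma,\sigma'$,
\begin{equation}\label{eq:hyp}
|u_x(\sigma)|,\ |u'_x(\sigma')|\leq h^{21},\qquad |u_x(\sigma)-u'_x(\sigma')|\leq h^{21}e^{-d(x,Y)},
\end{equation}
where $Y=V^c\cup\{y:\sigma_y\neq\sigma'_y\}$. Then there is a coupling of $\nu$ and $\nu'$ such that
\[
\Pr(\sigma_x\neq\sigma'_x)\leq e^{20-d(x,V^c)/L}\quad\text{for all }x\in\Lambda.
\]
\end{thm}

We first bound the influence of the boundary in the unperturbed model. We then compare $\nu$ and $\nu'$ with this model through a block dynamics, in the spirit of \cite{MO94}.

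\subsection{Influence of the boundary}

The first lemma follows the classical method of Lebowitz and Penrose \cite{LP74}. Its proof is in Appendix \ref{sec:app}.

\begin{lem}\label{lem:LY}
Let $0<h\leq1$ and $m\geq1$. Consider two Ising measures with parameters $(\beta,h)$, each on a finite set containing $B_m$ and with free or $+$ boundary condition. Their probabilities of $\{\sigma_0=+1\}$ differ by at most $4h^{-1}e^{-hm}$.
\end{lem}

For the $-$ boundary condition we use the Edwards--Sokal coupling \cite{ES88}. The qualitative form of the next estimate is contained in \cite{SS95,Ott20}, but we need its dependence on $h$.

\begin{lem}\label{lem:mix}
If $0<h\leq1$, $0<\beta\leq1/h$ and $m\geq52h^{-4}$, then
\[
\mu^+_{B_{4m}}(\sigma_0=+1)-\mu^-_{B_{4m}}(\sigma_0=+1)\leq4me^{-hm}.
\]
\end{lem}

\begin{proof}
Consider first the Ising model on a finite set $G$, with a set $E$ of additional edges joining sites of $G$ to spins frozen at $-1$. Given the spins, open each edge whose ends agree, independently with probability $p=1-e^{-2\beta}$. Let $C$ be the set of sites of $G$ joined to a frozen spin by an open path. We claim that
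\begin{equation}\label{eq:cluster}
\Pr(|C|\geq s)\leq e^{2\beta|E|-2hs}.
\end{equation}
Fix the set $O\subset E$ of open additional edges. Close these edges and turn the spins of $C$ to $+1$. This map is injective, since $C$ can be recovered from $O$ and the open edges of $G$. It multiplies the joint weight of spins and edges by $e^{2h|C|}((1-p)/p)^{|O|}$. Summing over $O$ gives \eqref{eq:cluster}, because $\sum_O(p/(1-p))^{|O|}=e^{2\beta|E|}$.

Now take $G=B_{4m}$ with $-$ boundary condition, so that $|E|\leq48m$. By \eqref{eq:cluster},
\[
\Pr(|C|\geq52mh^{-2})\leq e^{96m/h-104m/h}\leq e^{-hm}.
\]
For $2m\leq j<4m$, let $C_j$ be the set of sites joined to the boundary by an open path within $B_{4m}\setminus B_j$. Let $E_j$ be the set of edges between $C_j$ and $B_j$. Then $|E_j|$ is at most the number of sites of $C$ at distance $j+1$ from $0$. So if $|C|<52mh^{-2}$, some $j$ satisfies $|E_j|\leq26h^{-2}$.

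Given $C_j$, the configuration on $B_{4m}\setminus C_j$ has the law of the first paragraph with $E=E_j$. If $C$ meets $B_m$, the cluster of the frozen spins in this smaller system has at least $m$ sites. Hence
\[
\Pr\big(|E_j|\leq26h^{-2},\ C\cap B_m\neq\emptyset\big)\leq e^{52h^{-3}-2hm}\leq e^{-hm}.
\]
Altogether, $C$ meets $B_m$ with probability at most $(2m+1)e^{-hm}$. Given $C$, the spins on $B_{4m}\setminus C$ form an Ising model with free boundary condition. When $C$ avoids $B_m$, Lemma \ref{lem:LY} compares this model with $\mu^+_{B_{4m}}$. The result follows from $2m+1+4/h\leq4m$.
\end{proof}

\subsection{Coupled updates}

We now work under the hypotheses of Theorem \ref{thm:robust}. A \emph{block} is a square of the form $o+4Lz+\{1,\dots,4L-1\}^2$ contained in $V$, where $z\in\Z^2$ and the \emph{offset} $o$ belongs to $\{0,2L\}^2$. The boundary of a block meets no block with the same offset. If $B(x,20L)\subset V$, some block contains $B(x,L-1)$.

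The \emph{reference update} $F_B(\sigma,U)$ resamples the block $B$ from the Ising measure with boundary condition $\sigma$. It draws the spins one after the other, using a family $U$ of independent uniform variables. The new spins depend on $\sigma$ only through $\partial B$, and they are increasing functions of $\sigma$.

Let $\nu_B^\sigma$ and $\nu_B'^{\sigma}$ be the conditional laws of $\nu$ and $\nu'$ on $B$, given $\sigma$ outside $B$. Put $\epsilon=16L^2h^{21}$. If the logarithm of the ratio of two probabilities has oscillation at most $a$, their total variation distance is at most $a$. We bound this oscillation by flipping the spins of $B$ one at a time and using \eqref{eq:hyp}. This gives:
\begin{itemize}
\item $\nu_B^\sigma$ and $\nu_B'^{\sigma}$ are within $\epsilon$ of the law of the reference update;
\item if $\sigma=\sigma'$ on $\partial B$, then $\nu_B^\sigma$ and $\nu_B'^{\sigma'}$ are within $\epsilon\sum_{y\in Y}e^{-d(y,B)}$ of each other.
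\end{itemize}

The \emph{coupled update} of a pair $(\sigma,\sigma')$ on $B$ uses a fresh family $U$. It first draws $\zeta\sim\nu_B^\sigma$, optimally coupled with $F_B(\sigma,U)$. It then draws $\zeta'\sim\nu_B'^{\sigma'}$, optimally coupled with $\zeta$ if $\sigma=\sigma'$ on $\partial B$, and with $F_B(\sigma',U)$ otherwise. Finally it writes $(\zeta,\zeta')$ on $B$.

We say that there is a \emph{fault} if $\zeta$ or $\zeta'$ differs from its reference update. We say that there is a \emph{leak} if $\sigma=\sigma'$ on $\partial B$ but $\zeta\neq\zeta'$. Given $(\sigma,\sigma')$,
\begin{equation}\label{eq:fault}
\Pr(\text{fault})\leq3\epsilon,\qquad\Pr(\text{leak})\leq\epsilon\sum_{y\in Y}e^{-d(y,B)}.
\end{equation}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:robust}]
Put $m=\lceil h^{-5}\rceil$, so that $L=4m+1$, and assume $h_0\leq1/52$. If there is no block, the conclusion is trivial. Otherwise, list the blocks offset by offset and update them cyclically in this order.

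A full cycle is an affine map from the compact convex set of couplings of $\nu$ and $\nu'$ to itself, so it has a fixed point. We thus get a process $(\sigma(t),\sigma'(t))_{t\in\Z}$ whose law is periodic in $t$ and has marginals $\nu$ and $\nu'$. Let $p_y(t)=\Pr(\sigma_y(t)\neq\sigma'_y(t))$ for $y\in V$, and $p_y(t)=1$ for $y\notin V$. Set
\[
f(y)=e^{-d(y,V^c)/L},\qquad A=\max_{y,t}\frac{p_y(t)}{f(y)}<\infty.
\]
It suffices to show that $A\leq e^{20}$. Sites with $d(x,V^c)\leq20L$ satisfy $p_x(t)\leq e^{20}f(x)$. So fix $x$ with $B(x,20L)\subset V$, fix $t$, and let $t_0$ be the time one cycle earlier.

The updates between $t_0$ and $t$ form at most five rounds, each using a single offset. A block meeting $B(x,n)$ lies, with its boundary, in $B(x,n+4L)$. Call a block \emph{near} if it lies in $B(x,20L)$. There are at most $500$ near blocks. Let $F$ be the composition of the reference updates between $t_0$ and $t$. Induction over the rounds, with radii decreasing by $4L$, gives two facts.
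\begin{enumerate}
\item If no near block has a fault, then $\sigma_x(t)$ and $\sigma'_x(t)$ both lie between $F(-1)_x$ and $F(+1)_x$.
\item If $\sigma(t_0)=\sigma'(t_0)$ on $B(x,20L)$ and no near block has a leak, then $\sigma_x(t)=\sigma'_x(t)$.
\end{enumerate}
Apply (PW), omitting all the updates except that of a block containing $B(x,4m)$. By monotonicity and Lemma \ref{lem:mix},
\[
\Pr\big(F(-1)_x\neq F(+1)_x\big)\leq4me^{-hm}.
\]
The map $F$ is independent of the state at time $t_0$. Write $t_B$ for the time just before the update of $B$. The two facts and \eqref{eq:fault} give
\[
p_x(t)\leq(4me^{-hm}+1500\epsilon)\sum_{y\in B(x,20L)}p_y(t_0)+\epsilon\sum_{B\text{ near}}\ \sum_{y\in\Z^2}e^{-d(y,B)}p_y(t_B).
\]
In the first sum $f(y)\leq e^{20}f(x)$, and in the second $f(y)\leq e^{20+d(y,B)/2}f(x)$. Since $\sum_ye^{-d(y,B)/2}=O(L^2)$, there is an absolute constant $C$ such that
\[
p_x(t)\leq C\big(m^3e^{-hm}+m^4h^{21}\big)\,A\,f(x).
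\]
The factor in parentheses tends to $0$ with $h$. For $h_0$ small enough we obtain $A\leq\max(e^{20},A/2)$, hence $A\leq e^{20}$.
\end{proof}

\section{Tiling lemmas}\label{sec:tiles}

The goal of this section is Proposition \ref{prop:tiles}, which is purely combinatorial. From now on $K=100$.

A \emph{tile} $t$ has a color $t(e)$ on each side $e\in\{\pm e_1,\pm e_2\}$. One color is called \emph{empty}. A \emph{patch} is a family of tiles $(t_x)_{x\in D}$, with $D\subset\Z^2$ finite and possibly empty, such that
\[
x\in D\text{ and }t_x(e)\text{ nonempty}\quad\Longrightarrow\quad x+e\in D\text{ and }t_{x+e}(-e)=t_x(e).
\]
Given a rectangle $\Rect$, a finite set $I\subset\Z^2$ is \emph{admissible} if no site belongs to more than $K$ of the rectangles $x+\Rect$, $x\in I$.

\begin{prop}\label{prop:tiles}
From a Turing machine $\M$ one can compute a finite set $T$ of tiles, a height $j(t)\in\{1,\dots,K\}$ for each tile, and a subset of tiles called seeds, with the following properties. The colors are words of length at most $K$, the empty color is the empty word, and each tile has a nonempty side. Moreover:
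\begin{enumerate}
\item If $\M$ does not halt, the only patch is the empty one.
\item If $\M$ halts, there is a rectangle $\Rect\ni0$, with $n\geq4$ sites and $n'$ edges, such that taking the positions of the seeds is a bijection from patches to admissible sets. The patch associated with $I$ has support $I+\Rect$. Its heights add up to $n|I|$, and the lengths of the colors on its edges add up to $n'|I|$.
\end{enumerate}
\end{prop}

\subsection{One computation}

We use the standard simulation of a machine by tiles \cite{Ber66,Kar94}. Our machines have a one-sided tape, initially filled with a symbol $\square$ that they never write. They start on the leftmost cell in a non-halting state, move at every step, and never leave the tape. Any machine can be put in this form without changing whether it halts.

A \emph{basic tile} has a column class (left, middle or right), a row class (bottom, middle or top) and a \emph{content}, which is a tape symbol, possibly with a head and its state. Each of its west and east sides may carry a \emph{message}, which is a state with a horizontal arrow. The rules are as follows.
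\begin{itemize}
\item There is no message on a top tile, on the west side of a left tile, or on the east side of a right tile.
\item A bottom tile contains $\square$. It has a head if and only if it is a left tile, and this head is in the initial state.
\item If a non-top tile has a head, its state is not halting. Its only message is the next state, pointing outward on the side to which the head moves. Its \emph{output} is the symbol written.
\item A non-top tile without a head has at most one message, pointing inward. Its output is its symbol, with a head in the state of the message if there is one.
\item A head in a top tile is in a halting state. The content of a top right tile is not $\square$ alone.
\end{itemize}
The west side of a left tile, the east side of a right tile, the south side of a bottom tile and the north side of a top tile are empty. The other west and east sides are colored by the row class and the message. The other south sides are colored by the column class and the content, and the other north sides by the column class and the output.

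A \emph{diagram} is a tiling of a rectangle by basic tiles with matching colors, whose empty sides are exactly the outer ones.

\begin{lem}\label{lem:diagram}
A diagram exists if and only if $\M$ halts. It is then unique up to translation.
\end{lem}

\begin{proof}
The bottom row is the initial configuration, and each further row is the successor of the one below. The head stays in the rectangle and halts exactly in the top row. The last rule says that it has visited the last column. So the height, the width and the tiles are all determined. Conversely, a halting run gives such a tiling.
\end{proof}

\subsection{Overlapping computations}

Give \emph{rank} $2$ to the bottom left tiles, rank $1$ to the other bottom tiles, and rank $0$ to the rest. An element of $T$ is a list $(t_1,\dots,t_j)$ of basic tiles, with $1\leq j\leq K$, whose ranks are non-decreasing and which has at most one entry of rank $2$. Its height is $j$, and it is a seed if it has an entry of rank $2$. Its color on the side $e$ is the word formed by the nonempty colors among $t_1(e),\dots,t_j(e)$, in this order.

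\begin{proof}[Proof of Proposition \ref{prop:tiles}]
Suppose that $\M$ halts. Let $\Rect$ be the rectangle of its diagram, with bottom left corner $0$. Both its sides have at least two sites. Order $\Z^2$ by the second coordinate, then by the first. Given an admissible $I$, put a copy of the diagram on $x+\Rect$ for each $x\in I$, and at every site list the basic tiles in the order of their corners $x$. At the site $y$, the copy with corner $x$ has positive rank if and only if $x_2=y_2$, and rank $2$ if and only if $x=y$. So the lists belong to $T$. They form a patch with seeds $I$, and with the stated support, heights and lengths.

Conversely, take a nonempty patch, for an arbitrary $\M$. Across each edge, link the two entries that provide the $i$-th letter of the common color, for each $i$. Links preserve the order of the entries. Horizontal links preserve the row class, and vertical links preserve the column class.

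Consider the entries at $y$ that are neither right nor top, and the entries at $y+e_1+e_2$ that are neither left nor bottom. Going east then north is an increasing bijection from the first set to the second, and so is going north then east. Two increasing bijections between finite totally ordered sets are equal. Hence east and north links commute.

From any entry, go west and then south as far as possible. This leads to an entry of rank $2$. Suppose that exactly $a-1$ east links and $b-1$ north links can be followed from it. By commutation and the preservation of classes, its connected component is an $a\times b$ rectangle of entries, which is a diagram. By Lemma \ref{lem:diagram}, $\M$ halts and each component is a copy of the diagram. Their corners are distinct, since a list has at most one entry of rank $2$. These corners form an admissible set.

It remains to check the order in the lists. Take two overlapping components, with the corner $x$ before the corner $x'$. Their intersection is connected, so their relative order is the same at all its sites. At its bottom left site, the component of $x'$ has strictly larger rank. Hence it comes later, and the patch is the one built in the first paragraph.
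\end{proof}

\section{Undecidability}\label{sec:undec}

We can now reduce the halting problem to the absence of a phase transition.

\begin{thm}\label{thm:main}
There is an algorithm which, given a Turing machine $\M$, produces an interaction $\Phi_\M$ on $\Z^2$, with values in $\{-101,\dots,101\}$, such that:
\begin{enumerate}
\item If $\M$ does not halt, then for every $\beta>0$ the Gibbs measures of $\Phi_\M$ are in bijection with those of the Ising model with parameters $(\beta,0)$, and $P_{\Phi_\M}-P_{\rm Ising}$ is analytic on $(0,\infty)$. So there is coexistence exactly for $\beta>\beta_c$, and a singularity at $\beta_c$.
\item If $\M$ halts, then $\Phi_\M$ is weakly mixing at every $\beta>0$. So there is neither coexistence nor a singularity at any $\beta>0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
In every dimension $d\geq2$, no algorithm decides whether a given nearest-neighbor interaction has coexistence at some $\beta$, whether it has coexistence at $\beta=1$, or whether it has a singularity. No algorithm computes the critical temperature with error at most $2$, even on the interactions for which it is positive.
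\end{cor}

\begin{proof}
For $d=2$, the first assertion follows from the theorem, since $\beta_c<1$. For the second, take two non-interacting layers, one with the interaction $3\Phi_\M$ and one with the zero-field Ising interaction. The finite-volume measures are products, so there is coexistence if and only if there is coexistence in one layer. The critical temperature is $1/\beta_c$ if $\M$ halts and $3/\beta_c$ otherwise, and $2/\beta_c>4$. For $d>2$, use non-interacting parallel planes. This changes neither the pressure nor the values of $\beta$ with coexistence.
\end{proof}

\subsection{Description of the interaction}

\subsubsection{Spins}

Let $T$ be given by Proposition \ref{prop:tiles}, and take an integer $N\geq\max(100|T|,10^4,1/h_0)$. Fix a map $t(\cdot)$ from $\{1,\dots,N^K\}$ to $T\cup\{\text{blank}\}$ under which each tile of height $j$ has $N^{K-j}$ preimages. At most one value in $100$ is sent to $T$. All the sides of the blank are empty.

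A spin is a pair $(\sigma,\eta)$, where $\sigma=\pm1$. Its \emph{auxiliary part} $\eta=(c,k,s,r)$ consists of:
\begin{itemize}
\item a bit $c\in\{0,1\}$ and an index $k\in\{1,\dots,N^K\}$;
\item signs $s(e,i)=\pm1$, for the four directions $e$ and $1\leq i\leq K$;
\item signs $r(e,i)=\pm1$, for $e\in\{e_1,e_2\}$ and $1\leq i\leq K$.
\end{itemize}
The spin \emph{displays} the tile $\tau=t(k)$, with one exception: if $t(k)$ is a seed and $(\sigma,c)\neq(+1,1)$, it displays the blank.

The \emph{channels} of $\tau$ are the pairs $(e,i)$ with $i$ at most the length of $\tau(e)$. Define $\hat s$ from $s$ by replacing the sign of the first channel, in some fixed order, with the product of the signs of the other channels. If $s$ is uniform, then $\hat s$ is uniform among the signs whose product over the channels is $1$. So for a set $J$ of channels of $\tau$,
\begin{equation}\label{eq:parity}
\mathbb E\prod_{(e,i)\in J}\hat s(e,i)=\begin{cases}1&\text{if $J$ contains no channel or all of them,}\\0&\text{otherwise.}\end{cases}
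\end{equation}

\subsubsection{Energy}

For an edge $xy$ with $y=x+e$ and $e\in\{e_1,e_2\}$, and for $1\leq i\leq K$, put
\[
m_{xy,i}=\begin{cases}\hat s_x(e,i)\,\hat s_y(-e,i)&\text{if $\tau_x(e)=\tau_y(-e)$ and this word has length at least $i$,}\\0&\text{otherwise.}\end{cases}
\]
Let $\chi_{xy,i}=m_{xy,i}$ if this number is not $0$, and $\chi_{xy,i}=r_x(e,i)$ otherwise. The interaction $\Phi_\M$ is given by
\[
H=-\sum_{xy}\sigma_x\sigma_y+H',\qquad H'=\sum_xc_x-\sum_{xy}\sum_{i=1}^K\chi_{xy,i}.
\]
It does not depend on $\beta$.

Fix $\beta>0$ and put $\theta=\tanh\beta$. Each sign $r$ appears on a single edge. Averaging the factor $\exp(\beta\sum_i\chi_{xy,i})$ over these signs gives $(\cosh\beta)^Kg_{xy}$, where
\[
g_{xy}=\prod_{i=1}^K(1+\theta\,m_{xy,i}).
\]
Let $\pi$ be the law of $\alpha=(c,k,s)$ under which the three parts are independent, $k$ and $s$ are uniform, and $\pi(c=1)=1/(1+e^\beta)$.

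\subsection{The effective field}

Let $\Lambda$ be finite, let $\xi$ be a fixed or free boundary condition, and let $\sigma\in\{\pm1\}^\Lambda$. Denote by $W_\Lambda^\xi(\sigma)$ the sum of $e^{-\beta H'}$ over the auxiliary parts in $\Lambda$, and by $\rho_\Lambda^{\sigma,\xi}$ the corresponding probability. So $\rho_\Lambda^{\sigma,\xi}$ is the conditional law of $\eta$ given $\sigma$, and the marginal weight of $\sigma$ is its zero-field Ising weight times $W_\Lambda^\xi(\sigma)$.

If $\M$ does not halt, put $\lambda=0$. If it halts, put
\begin{equation}\label{eq:lambda}
\lambda=\frac{\theta^{n'}}{N^n(1+e^\beta)}>0.
\end{equation}
The first lemma says that only complete and correct runs contribute.

\begin{lem}\label{lem:exact}
Let $\Lambda$ have $\ell$ edges, and put $w_\Lambda=\big(2^{6K}N^K(1+e^{-\beta})\big)^{|\Lambda|}(\cosh\beta)^{K\ell}$. If $\M$ does not halt, then $W_\Lambda^{\rm free}(\sigma)=w_\Lambda$. If it halts, then
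\[
W_\Lambda^{\rm free}(\sigma)=w_\Lambda\sum_I\lambda^{|I|},
\]
where $I$ ranges over the admissible sets with $I+\Rect\subset\Lambda$ and $\sigma=+1$ on $I$.
\end{lem}

\begin{proof}
The quotient $W_\Lambda^{\rm free}(\sigma)/w_\Lambda$ is the expectation of $\prod_{xy,i}(1+\theta m_{xy,i})$ under $\pi^{\otimes\Lambda}$. Expand this product, and average first over the signs $s$. By \eqref{eq:parity}, a term survives exactly when the colors match on each edge that it uses, and at each site it uses no channel or all of them. The tiles displayed at the sites that it uses then form a patch. Conversely, each patch formed by displayed tiles comes from exactly one term. The value of this term is $\theta$ to the power of the total length of the colors on the edges.

A given tile of height $j$ is displayed at $x$ with probability $N^{-j}$, multiplied by $\mathbf 1_{\sigma_x=+1}/(1+e^\beta)$ if it is a seed. Proposition \ref{prop:tiles} now gives both formulas.
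\end{proof}

Next, the auxiliary parts are mixing uniformly in $\sigma$ and $\beta$.

\begin{lem}\label{lem:aux}
If $\Delta\subset U\subset\Lambda\cap\Lambda'$ and $\sigma=\sigma'$ on $U$, then
\[
\|\rho_\Lambda^{\sigma,\xi}-\rho_{\Lambda'}^{\sigma',\xi'}\|_\Delta\leq200\sum_{x\in\Delta}e^{-2d(x,U^c)}.
\]
\end{lem}

\begin{proof}
Sum out the signs $r$. On $\{x:d(x,U^c)\geq2\}$, the variables $\alpha_x$ form a Markov field with the same conditional laws for both measures. Given the neighbors, $\alpha_x$ has law $G_x\pi/\pi(G_x)$, where $G_x$ is the product of the four factors $g$ at $x$.

If $t(k_x)$ is blank, then $G_x=1$. In every case, \eqref{eq:parity} shows that the average of $G_x$ over $s_x$ lies in $[0,2]$. Hence
\begin{equation}\label{eq:G}
0.99\leq\pi(G_x)\leq1.01.
\end{equation}
All the conditional laws therefore dominate $\pi(\,\cdot\cap\{t(k)\text{ blank}\})/1.01$, which has mass at least $0.98$. So (BM) applies with $p=0.02$.

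An open path from $x$ to the boundary of this field has at least $d(x,U^c)-1$ sites. Since $4p\leq e^{-2}$, such a path exists with probability at most $e^{2-2d(x,U^c)}$. Finally, given all the $\alpha_y$, the $r_x$ are independent, and the law of $r_x$ depends only on $\sigma$ and $\alpha$ at $x$, $x+e_1$ and $x+e_2$. This gives the bound with the constant $3e^4<200$. The bound is trivial if some $x\in\Delta$ has $d(x,U^c)\leq2$.
\end{proof}

For $x\in\Lambda$ with all its neighbors in $\Lambda$, define
\[
Q_x^{\Lambda,\xi}(\sigma)=W_\Lambda^\xi(\sigma^{x,+})/W_\Lambda^\xi(\sigma^{x,-}).
\]

\begin{lem}\label{lem:field}
We have $\frac12\leq Q_x^{\Lambda,\xi}\leq\frac32$. If $\sigma=\sigma'$ on $U\subset\Lambda\cap\Lambda'$, then
\begin{equation}\label{eq:Q1}
|Q_x^{\Lambda,\xi}(\sigma)-Q_x^{\Lambda',\xi'}(\sigma')|\leq6000\,e^{-2d(x,U^c)}.
\end{equation}
Moreover,
\begin{equation}\label{eq:Q2}
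|Q_x^{\Lambda,\xi}(\sigma)-(1+\lambda)|\leq\lambda^{51}+6000\,e^{-2d(x,\Lambda^c)}.
\end{equation}
\end{lem}

\begin{proof}
Let $G_x^\pm$ be the function $G_x$ for $\sigma_x=\pm1$. Sum over $\alpha_x$ and over the signs $r$ of the four edges at $x$. This shows that $Q_x^{\Lambda,\xi}(\sigma)$ is the expectation of $\pi(G_x^+)/\pi(G_x^-)$ under $\rho_\Lambda^{\sigma^{x,-},\xi}$. This quotient depends only on the four neighbors of $x$, and it lies in $[\frac12,\frac32]$ by \eqref{eq:G}. So \eqref{eq:Q1} is trivial if $d(x,U^c)\leq1$. Otherwise it follows from Lemma \ref{lem:aux}, since $800e^2<6000$.

By \eqref{eq:Q1} with $U=\Lambda$, it remains to bound $|Q_x-(1+\lambda)|$ by $\lambda^{51}$ in a large box with free boundary condition. If $\M$ does not halt, then $Q_x=1$ there by Lemma \ref{lem:exact}. If it halts, the same lemma gives
\[
Q_x=1+\lambda\Pr(I\cup\{x\}\text{ is admissible}),
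\]
where $I$ is drawn with weight $\lambda^{|I|}$ among the sets that appear for $\sigma^{x,-}$. This family is closed under taking subsets, so $\Pr(J\subset I)\leq\lambda^{|J|}$ for every $J$. If $I\cup\{x\}$ is not admissible, then $I$ contains $K$ points of $x+\Rect-\Rect$, a set of at most $4n$ sites. This has probability at most $(4n\lambda)^K\leq\lambda^{50}$, because $4n\leq N^{n/2}\leq\lambda^{-1/2}$.
\end{proof}

\subsection{Case where the machine runs forever}

Here $\lambda=0$, and Lemma \ref{lem:exact} gives
\[
P_{\Phi_\M}(\beta)=P_{\rm Ising}(\beta)+\log\big(2^{6K}N^K(1+e^{-\beta})\big)+2K\log\cosh\beta.
\]

Let $\mu$ be a Gibbs measure. Condition on all the Ising spins except $\sigma_x$, and on the auxiliary parts outside a large box. The odds of $\sigma_x=+1$ are then $\exp(2\beta\sum_{y\sim x}\sigma_y)\,Q_x$. By \eqref{eq:Q2}, $Q_x$ tends uniformly to $1$ as the box grows. So the law $\nu$ of $\sigma$ under $\mu$ is a Gibbs measure of the zero-field Ising model.

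By Lemma \ref{lem:aux}, as $\Lambda$ increases to $\Z^2$ the measures $\rho_\Lambda^{\sigma,\xi}$ converge to a limit $\rho^\sigma$, uniformly in the boundary condition. This limit is the conditional law of $\eta$ given $\sigma$ under $\mu$. Hence $\nu$ determines $\mu$.

Conversely, let $\nu$ be a Gibbs measure of the zero-field Ising model, and put $\mu(d\sigma,d\eta)=\nu(d\sigma)\rho^\sigma(d\eta)$. Under $\mu$, a change of $\eta_x$ has the density prescribed by $e^{-\beta H}$, because this is true of the measures $\rho_\Lambda^{\sigma,\xi}$. Let $\varphi(\eta)$ be the local factor by which $e^{-\beta H'}$ is multiplied when $\sigma_x$ goes from $-1$ to $+1$. Then
\[
\rho_\Lambda^{\sigma^{x,+},\xi}=\varphi\,\rho_\Lambda^{\sigma^{x,-},\xi}\big/Q_x^{\Lambda,\xi}(\sigma),
\]
and in the limit $\rho^{\sigma^{x,+}}=\varphi\,\rho^{\sigma^{x,-}}$. So a change of $\sigma_x$ also has the prescribed density, and $\mu$ is a Gibbs measure. This proves the first part of Theorem \ref{thm:main}.

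\subsection{Case where the machine halts}

Put $h=\frac12\log(1+\lambda)$, so that $\lambda/3\leq h\leq\lambda$. By \eqref{eq:lambda}, we have $h\leq1/N\leq\min(h_0,10^{-4})$ and $h\leq e^{-\beta}\leq1/\beta$. Thus $(\beta,h)$ is in the range of Theorem \ref{thm:robust}, for every $\beta>0$. The bit $c$ was introduced to make this true for large $\beta$.

Choose $D\geq2$ such that $12000e^{-2D}\leq\lambda^{50}/2$. Given a finite $\Lambda$ and boundary conditions $\xi,\xi'$, let $V=\{x:d(x,\Lambda^c)\geq D\}$. Let $\nu$ and $\nu'$ be the laws of $\sigma$ under $\gamma_\Lambda^\xi$ and $\gamma_\Lambda^{\xi'}$. The excess field \eqref{eq:excess} of $\nu$ is
\[
u_x=\log Q_x^{\Lambda,\xi}-\log(1+\lambda),
\]
and similarly for $\nu'$. The logarithm is $2$-Lipschitz on $[\frac12,\infty)$, so \eqref{eq:Q2} gives $|u_x|,|u'_x|\leq\lambda^{50}$ for $x\in V$. Together with \eqref{eq:Q1} for $U=Y^c$, this yields
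\[
|u_x(\sigma)-u'_x(\sigma')|\leq\min\big(2\lambda^{50},\,12000e^{-2d(x,Y)}\big)\leq200\lambda^{25}e^{-d(x,Y)},
\]
where we bounded the minimum by the geometric mean. Since $h\leq10^{-4}$, we have $200\lambda^{25}\leq200(3h)^{25}\leq h^{21}$. So \eqref{eq:hyp} holds.

Take the coupling given by Theorem \ref{thm:robust}, and let $U=\{y\in\Lambda:\sigma_y=\sigma'_y\}$. For all $y\in\Z^2$,
\[
\Pr(y\notin U)\leq e^{20+D/L}\,e^{-d(y,\Lambda^c)/L}.
\]
Given $(\sigma,\sigma')$, we couple the auxiliary parts on $\Delta$ by Lemma \ref{lem:aux}. If $\Delta\not\subset U$, the bound of that lemma exceeds $1$. Therefore
\[
\|\gamma_\Lambda^\xi-\gamma_\Lambda^{\x i'}\|_\Delta\leq200\sum_{x\in\Delta}\sum_{y\in\Z^2}e^{-2d(x,y)}\Pr(y\notin U)\leq C\sum_{x\in\Delta}e^{-d(x,\Lambda^c)/L},
\]
where $C$ and $L$ depend only on $\M$ and $\beta$. This is weak mixing. It excludes coexistence, and by (MOS) it excludes a singularity. The proof of Theorem \ref{thm:main} is complete.\qed

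\section{Remaining questions}

\begin{itemize}
\item When the machine runs forever, coexistence rests on an exact cancellation, and a small external field destroys it, as in the Ising model. Can one decide whether a model has a transition that survives all small perturbations of the interaction? The fault-tolerant constructions of G\'acs \cite{Gac01} may be relevant.
\item The number of spin values of $\Phi_\M$ grows with $\M$. Does the result hold for a fixed spin set, for instance for two spin values and translation-invariant interactions of finite range?
\item Uniqueness at a given rational $\beta$ is a $\Pi^0_2$ property, and Theorem \ref{thm:main} shows that it is $\Sigma^0_1$-hard. We have not determined its exact position in the arithmetical hierarchy.
\end{itemize}

\appendix
\section{A deferred proof from section \ref{sec:ising}}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:LY}]
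Put $z=e^{-2h}$ and regard it as a complex variable. In the first model, the configuration whose set of $-1$ spins is $S$ has weight
\[
w(S)=e^{-2\beta\,\mathrm{cut}(S)}\prod_{x\in S}ze^{-2\beta n_x},
\]
where $\mathrm{cut}$ counts edges inside the volume and $n_x$ is the number of frozen $+1$ neighbors of $x$. Write the total weight as $Z=Z_++Z_-$, according to the value of $\sigma_0$. By (LY), for $0<|z|<1$ we have $Z_++(\zeta/z)Z_-\neq0$ whenever $|\zeta|<1$. Hence $Z_+\neq0$ and $|Z_-|\leq|z|\,|Z_+|$. So $Z_-/Z$ is holomorphic in the unit disc, with modulus at most $1/(1-|z|)$.

Use primes for the second model, and let $\psi=Z_-/Z-Z'_-/Z'$. Then
\[
ZZ'\psi=\sum_{S,S'}w(S)w'(S')\big(\mathbf 1_{0\in S}-\mathbf 1_{0\in S'}\big).
\]
If $|S|+|S'|<m$, the connected component of $0$ in $S\cup S'$ lies in $B_{m-1}$, where $w$ and $w'$ agree. The weights are multiplicative over non-adjacent sets. So exchanging $S$ and $S'$ on this component is an involution that preserves the product of the weights and changes the sign of the last factor. Since $Z(0)=Z'(0)=1$, the function $\psi$ vanishes to order at least $m$ at $0$. The Schwarz lemma on the disc of radius $e^{-h}$ gives
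\[
|\psi(e^{-2h})|\leq\frac{2e^{-hm}}{1-e^{-h}}\leq\frac4he^{-hm}.\qedhere
\]
\end{proof}

\end{document}
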